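\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\d{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\TM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tb}{\mathit{tb}}
\newcommand{\An}{\mathit{An}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right]}

\begin{document}

\title[Undecidability for Chekanov--Eliashberg algebras]{The isomorphism problem for Chekanov--Eliashberg algebras of Legendrian knots is undecidable}
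\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm can decide whether two Legendrian knots in $\R^3$ have stable tame isomorphic Chekanov--Eliashberg differential graded algebras, or isomorphic Legendrian contact homology, even when the knots have the same classical invariants. From a Turing machine we construct two knots that differ only in the order in which two satellite operations are applied. Their DGAs over $\Z/2$ are stable tame isomorphic if the machine halts, and otherwise they are distinguished by a representation over a graded Leavitt algebra.
\end{abstract}

\maketitle

\section{Introduction}

The Chekanov--Eliashberg differential graded algebra (DGA) of a Legendrian knot in $\R^3$ can be written down directly from a diagram of the knot. Chekanov \cite{Ch} proved that it is invariant under Legendrian isotopy up to stable tame isomorphism, and used it to distinguish two knots with the same smooth type, Thurston--Bennequin number, and rotation number. The difficulty in applying the invariant lies in deciding whether two given DGAs are equivalent. Much of the subject consists of tools for doing this. These include linearized homology \cite{Ch}, the characteristic algebra \cite{Ng}, counts of augmentations \cite{HR}, and finite-dimensional representations \cite{Si2}, which Ng and Rutherford \cite{NR} and Leverson and Rutherford \cite{LR} related to normal rulings of satellites. In this article we show that no collection of effective tools can be complete.

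Manolescu and Rozenblyum \cite{MR} recently proved that stable tame isomorphism is undecidable for abstract semifree DGAs, answering the noncommutative half of Problem 5.16 of the K3 problem list. Their DGAs are built from arbitrary presentations of algebras or groups. The DGAs of knots are much more special: for instance, their augmentations over all finite fields are counted by a single polynomial \cite{HR}. Moreover, Dynnikov and Prasolov \cite{DP} have shown that Legendrian isotopy itself is decidable. One might therefore expect the comparison problem to be solvable for those DGAs that arise from knots.

To state our results we distinguish three versions of the DGA of a knot $K$ with rotation number $0$, all of them $\Z$-graded and with coefficients reduced mod $2$. We write $\A(K)$ for Chekanov's original DGA over $\Z/2$, and $\A_t(K)$ for the DGA over $(\Z/2)[t^{\pm1}]$ of Etnyre, Ng, and Sabloff \cite{ENS}. We write $\A(K,*)$ for the version used in \cite{NR}, in which $t$ does not commute with the other generators.

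\begin{theorem}[cf.\ Theorem~\ref{thm:main}] \label{thm:intro}
There is no algorithm that takes fronts of two Legendrian knots $K_1,K_2\subset\R^3$, with the same smooth type, the same Thurston--Bennequin number, and rotation number $0$, and decides whether $\A(K_1)$ and $\A(K_2)$ are stable tame isomorphic. It is also undecidable whether they are quasi-isomorphic, and whether their homologies are isomorphic as graded algebras. The same statements hold for $\A_t$.
\end{theorem}

\noindent
Thus comparing the DGAs of two Legendrian knots is strictly harder than comparing the knots. There are consequences both for proving that DGAs differ and for proving that they agree.

\begin{corollary} \label{cor:intro}
Consider pairs of knots as in Theorem~\ref{thm:intro}.
\begin{itemize}
\item[(i)] Take any procedure, not required to terminate, that outputs only correct assertions that $\A(K_1)$ and $\A(K_2)$ are not stable tame isomorphic. Then it fails to distinguish some pair with non-isomorphic Legendrian contact homology.
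\item[(ii)] No computable function of the numbers of crossings and cusps bounds the length of the shortest description of a stable tame isomorphism, for the pairs that have one.
\end{itemize}
\end{corollary}

For the fully noncommutative DGA we prove the following.

\begin{theorem}[cf.\ Theorem~\ref{thm:nc}] \label{thm:intronc}
For pairs of knots as in Theorem~\ref{thm:intro}, it is undecidable whether $\A(K_1,*)$ and $\A(K_2,*)$ are quasi-isomorphic, and whether their homologies are isomorphic as graded algebras.
\end{theorem}

The starting point for the proofs is the computation of Ng and Rutherford \cite{NR} showing that a satellite replaces the generators of the DGA by matrices. We apply satellites with different numbers of strands to the two components of a link whose DGA has an invertible mixed generator. The result is an invertible rectangular matrix, that is, an isomorphism between two prescribed graded free modules. Isomorphisms of this kind were studied by Leavitt \cite{Le}, and related phenomena have been seen in particular characteristic algebras \cite{SVV,Si2,DRG}. Because such an isomorphism can be shifted in degree, finitely many of them can simulate a Turing machine, with the grading serving as the tape.

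From the machine we build two satellite operations that agree smoothly and differ in their gradings. Applying them in the two possible orders gives $K_1$ and $K_2$. Informally, the two knots correspond to canceling one or the other of two $2$-handles in a single Weinstein domain. Their DGAs are then the endomorphism algebras of the two cocores \cite{BEE}, and the cocores are isomorphic objects exactly when the machine halts. This picture, which is in the spirit of \cite{La,CEK}, guided the construction, but our proofs are combinatorial and do not use it. To obtain a stable tame isomorphism, and not just a quasi-isomorphism, we prove an algebraic criterion, Theorem~\ref{thm:criterion}.

\begin{remark}
Our method uses the $\Z$-grading in an essential way, and the knots it produces have no finite-dimensional representations. It does not address ungraded DGAs, knots with augmentations, or integer coefficients. The quasi-isomorphisms in Theorem~\ref{thm:intronc} need not preserve $t$, and we do not settle the stable tame isomorphism problem for $\A(K,*)$.
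\end{remark}

The paper is organized as follows. Section~\ref{sec:background} collects background on the Chekanov--Eliashberg algebra and on Leavitt algebras. Section~\ref{sec:algebra} introduces an equivalence relation on DGAs and compares it with stable tame isomorphism. In Section~\ref{sec:operations} we define operations on fronts and compute their effect on the DGA. Theorem~\ref{thm:intro} and Corollary~\ref{cor:intro} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:intronc} in Section~\ref{sec:nc}.

\section{Background}
\label{sec:background}

In this section we fix conventions for DGAs, recall a matrix description of the Chekanov--Eliashberg algebra, and record the result we need about Leavitt algebras. Throughout, $\F=\Z/2$.

\subsection{DGAs and stable tame isomorphism}

The ground ring is $\F$ or $\F[t^{\pm1}]$, with $|t|=0$. With the exception of $\A(K,*)$, a {\it DGA} is a free unital associative algebra on finitely many $\Z$-graded generators, with a differential $\d$ of degree $-1$. We require that the generators can be ordered so that each $\d x$ involves only generators preceding $x$, and we pass freely between such orders. An {\it extension} of a DGA is a DGA obtained from it by adjoining generators. We set $\chi(\A)=\sum_x(-1)^{|x|}$, the sum being over the generators.

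An {\it elementary automorphism} is a graded algebra automorphism that fixes all generators but one, $x$, and sends $x$ to $\lambda x+u$, where $\lambda$ is a unit of the ground ring and $u$ does not involve $x$. A {\it tame isomorphism} is a DGA isomorphism that is a composition of elementary automorphisms and a relabeling of generators. A {\it stabilization} adjoins generators $x,y$ with $\d x=y$. Two DGAs are {\it stable tame isomorphic} if they become tame isomorphic after stabilizations. This implies that they are quasi-isomorphic \cite{Ch,ENS}. The {\it characteristic algebra} \cite{Ng} is the quotient of a DGA by the two-sided ideal generated by the image of $\d$.

\subsection{The Chekanov--Eliashberg algebra} \label{ssec:CE}

Consider a front whose right cusps all lie on one vertical line, to the right of all other singularities, with a $\Z$-valued Maslov potential $\mu$. A knot has such a potential exactly when its rotation number is $0$. The DGA is generated by the crossings and right cusps \cite{Ng}, and its differential can be computed by sweeping a vertical line from left to right; compare \cite{Ka,Si1}.

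Number the strands along the line from top to bottom. Let $A$ be the strictly upper triangular matrix whose entry $A_{ij}$ is the sum of the words of the partial disks that begin at a left cusp and meet the line between strands $i$ and $j$. Then:
\begin{itemize}
\item A left cusp inserts a diagonal block $\mat0100$ into $A$, with zeros in the rest of the new rows and columns.
\item A crossing $q$ of strands $k,k+1$ has $|q|=\mu_k-\mu_{k+1}$ and $\d q=A_{k,k+1}$, computed just to its left. The matrix to its right is obtained from
\[
U^{-1}(AU+\d U),\qquad U=1+qE_{k,k+1},
\]
by interchanging the indices $k$ and $k+1$. Here $E_{ij}$ is a matrix unit.
\item A right cusp $c$ joining strands $k,k+1$ has $|c|=1$ and $\d c=1+A_{k,k+1}$.
\end{itemize}
At every stage $|A_{ij}|=\mu_i-\mu_j-1$ and $\d A=A^2$. For a knot $K$ these rules define $\A(K)$, and $\chi(\A(K))=\tb(K)$. To obtain $\A_t(K)$ or $\A(K,*)$, place the base point at a right cusp $z$ and replace the term $1$ in $\d z$ by $t^{\pm1}$. We always orient $K$ so that the exponent is $+1$.

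It is convenient to pass several crossings at once, using a form of K\'alm\'an's path matrix \cite{Ka}.

\begin{lemma} \label{lem:braid}
Suppose that part of the front is a braid in which no two strands cross twice. Number the strands by their positions at its left end, where the matrix is $A$, and let $I$ be the set of pairs $i<j$ that cross. After a tame change of generators, the crossings of the braid are the entries $U_{ij}$, $(i,j)\in I$, of an upper unitriangular matrix $U$ whose other off-diagonal entries vanish. With the same numbering, the matrix at the right end is
\[
\widetilde A=U^{-1}(AU+\d U),
\]
and $\d U$ is determined by the condition that $\widetilde A_{ij}=0$ for $(i,j)\in I$.
\end{lemma}

\begin{proof}
Iterating the crossing rule gives the formula, with $U=\prod(1+q_{ij}E_{ij})$, the product being taken over the crossings in order. Since $(i,j),(j,k)\in I$ implies $(i,k)\in I$, the matrix $U-1$ is supported on $I$. The entry $U_{ij}$ is $q_{ij}$ plus a polynomial in the $q_{kl}$ with $l-k<j-i$, so the change of generators is tame. The matrix $\widetilde A$ is strictly upper triangular for both the initial and the final order of the strands, so it vanishes on $I$. The equation $\d U=AU+U\widetilde A$ now determines $\d U$ and $\widetilde A$ by induction on $j-i$.
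\end{proof}

\subsection{Graded Leavitt algebras} \label{ssec:leavitt}

By a {\it polynomial} we mean an element of $\N[X^{\pm1}]$, which we view as a finite sum of monomials $X^e$ with repetitions allowed. Fix finitely many {\it relations} $u_r=v_r$ between nonzero polynomials. Let $\sim$ be the equivalence relation generated by
\[
y+X^ju_r\sim y+X^jv_r\qquad (y\in\N[X^{\pm1}],\ j\in\Z).
\]
For $u=\sum_aX^{e_a}$ and $v=\sum_bX^{f_b}$, a {\it $(u,v)$-matrix} over a graded algebra is a matrix whose $(a,b)$ entry is homogeneous of degree $2e_a-2f_b$. The {\it Leavitt algebra} $\cL$ of the relations is the graded $\F$-algebra generated by the entries of a $(u_r,v_r)$-matrix $g_r$ and a $(v_r,u_r)$-matrix $g_r'$ for each $r$, subject to $g_rg_r'=1$ and $g_r'g_r=1$.

We use the following theorem of Bergman \cite[Theorem 5.2]{Be}. Let $R$ be an algebra over a field, and let $P,P'$ be nonzero finitely generated projective $R$-modules. Form a new algebra by adjoining a universal isomorphism between $P$ and $P'$. Then its monoid of isomorphism classes of finitely generated projective modules is the quotient of that of $R$ by the single relation $[P]=[P']$. The graded version is a standard consequence.

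\begin{theorem}[cf.\ \cite{Be}] \label{thm:bergman}
There is an invertible $(u,v)$-matrix over $\cL$ if and only if $u\sim v$.
\end{theorem}

\begin{proof}
If $u\sim v$, we multiply block sums of identity matrices with the $g_r^{\pm1}$, together with permutation matrices.

For the converse, start with the product of copies of $\F$ with idempotents $\epsilon_j$, $|j|\le n$. Let $P(\sum X^{e_a})$ be the direct sum of the projective modules defined by the $\epsilon_{e_a}$. Form $R_n$ by adjoining a universal isomorphism $P(X^ju_r)\cong P(X^jv_r)$ for every $j,r$ such that all exponents lie in $[-n,n]$. A word of degree $2a-2b$ in the generators of $\cL$ has, for large $n$, a unique lift to a composable word from $\epsilon_a$ to $\epsilon_b$ in the generators of $R_n$. The defining relations lift in the same way. Verifying that two matrices over $\cL$ are inverse involves only finitely many words and relations. Hence an invertible $(u,v)$-matrix gives $P(u)\cong P(v)$ over some $R_n$, and repeated use of Bergman's theorem gives $u\sim v$.
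\end{proof}

\section{Equivalences of DGAs}
\label{sec:algebra}

Our fronts will have a very large number of crossings, most of which can be canceled a matrix at a time. In this section we set up such cancellations and determine when they preserve the stable tame isomorphism type.

\subsection{Colors and complexes}

A {\it coloring} of a DGA assigns to each generator a {\it type}, which is an ordered pair $(i,j)$ of colors. A word has type $(i,j)$ if its letters have types $(i,i_1),(i_1,i_2),\ldots,(i_r,j)$, and the empty word has type $(i,i)$ for every $i$. We require $\d x$ to be a sum of words of the same type as $x$. The DGA of a link is colored by its components \cite{Mi}. In the presence of a coloring, all matrices, homotopies, and maps are assumed to respect types.

\begin{definition}
A {\it complex} $M$ over $\A$ consists of integers $m_1,\ldots,m_n$, a color for each index, and a strictly upper triangular matrix $B_M$ over $\A$ with $|(B_M)_{ij}|=m_i-m_j-1$ and $\d B_M=B_M^2$. A {\it morphism} $F:M\to N$ of degree $d$ is a matrix with $|F_{ij}|=m_i-n_j+d$, and we set
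\[
\delta F=\d F+B_MF+FB_N.
\]
\end{definition}

Morphisms compose from left to right by matrix multiplication. We call $F$ {\it closed} if $\delta F=0$, and write $F\simeq F'$ if $F+F'=\delta H$ for some $H$. A {\it homotopy equivalence} is a closed morphism $F$ of degree $0$ that has an inverse up to $\simeq$. Any such inverse is denoted $F^{-1}$, and we write $M\simeq N$. A complex $M$ is {\it contractible} if $1_M\simeq0$. In that case every closed morphism into or out of $M$ has the form $\delta H$.

Write $\one$, or $\one_i$ to indicate its color, for the complex with $n=1$ and $m_1=0$. Write $M[k]$ for the result of adding $k$ to each $m_i$, and set $\chi(M)=\sum(-1)^{m_i}$. For a polynomial $u=\sum X^{e_a}$, let
\[
M^u=\bigoplus_aM[2e_a].
\]
Thus a morphism $\one^u\to\one^v$ of degree $0$ is a $(u,v)$-matrix. For $F:M\to N$ closed of degree $0$, the complex $\Cone(F)$ is $M[1]\oplus N$ with matrix $\mat{B_M}{F}{0}{B_N}$. It is contractible exactly when $F$ is a homotopy equivalence. A cycle of degree $0$ and type $(i,j)$ is {\it invertible} if it is a homotopy equivalence $\one_i\to\one_j$.

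\subsection{Cancellation} \label{ssec:cancel}

Let $F:M\to N$ be a closed morphism over $\A$. We write $\A\langle Y\mid\delta Y=F\rangle$ for the extension whose new generators are the entries of a morphism $Y:M\to N$ with $\delta Y=F$. They can be ordered by increasing $j-i$. We call $Y$ a {\it block}, and an {\it acyclic block} if $M$ or $N$ is contractible over $\A$. The next lemma extends an argument from Chekanov's invariance proof \cite{Ch}.

\begin{lemma}[Cancellation Lemma]
Let $\cC$ be an extension of $\A\langle Y\mid\delta Y=F\rangle$, where $Y$ is an acyclic block. Choose $H$ over $\A$ with $\delta H=F$, and let $\pi:\cC\to\overline{\cC}$ be the quotient that sets $Y=H$. Then there is a tame isomorphism $\cC\cong\overline{\cC}\langle Y'\mid\delta Y'=0\rangle$, fixing $\A$, under which $\pi$ sets $Y'=0$. The kernel of $\pi$ is acyclic.
\end{lemma}

\begin{proof}
Put $Y'=Y+H$. By symmetry we may assume that $\delta h=1_M$ for some $h$. For any extension $\cE$ of $\A$, the complex $\cE\langle Y'\rangle$ is the direct sum of $\cE$ and the ideal $I$ generated by the entries of $Y'$. Define $s:I\to I$ by replacing the first letter of the form $Y'_{ij}$ in a word by $(hY')_{ij}$. The equation $\delta h=1$ gives $\d s+s\d=1$.

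Now treat the remaining generators $x$ of $\cC$ in order. Suppose that those preceding $x$ generate a DGA of the form $\cE\langle Y'\rangle$, and write $\d x=e+y$ with $e\in\cE$ and $y\in I$. Then $\d y=0$, so after replacing $x$ by $x+s(y)$ we have $\d x=e$. We adjoin $x$ to $\cE$ and continue.
\end{proof}

We call $\pi$ a {\it cancellation}. For example, suppose that $\d x=y+u$, where $u$ involves only generators preceding $y$. Then the column $(x,y)^{\mathrm T}$ is an acyclic block with $M=\Cone(1)$, and we may cancel it by setting $x=0$ and $y=u$.

As in \cite{Dr}, for a cycle $w$ of degree $0$ we define
\[
\A[w^{-1}]=\A\langle H\mid\delta H=1_{\Cone(w)}\rangle .
\]
Explicitly,
\[
\d H_{21}=0,\quad \d H_{11}=1+wH_{21},\quad \d H_{22}=1+H_{21}w,\quad \d H_{12}=wH_{22}+H_{11}w,
\]
and we take $w^{-1}=H_{21}$. If $w$ is already invertible, then $H$ is an acyclic block.

\begin{definition}
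Two DGAs are {\it equivalent}, written $\A\approx\A'$, if they are joined by a chain of tame isomorphisms, cancellations, and their reverses. A {\it labeled} DGA is a colored DGA with a list of cycles of degree $0$, its {\it labels}. In an equivalence of labeled DGAs, each map must preserve the labels up to $\simeq$.
\end{definition}

By the Cancellation Lemma, equivalent DGAs admit quasi-isomorphisms in both directions, preserving colors and preserving labels up to $\simeq$. In particular, a relation such as $\one_i^u\simeq\one_j^v$ holds over one of them if and only if it holds over the other. Note also that a tame isomorphism or cancellation out of $\cC$ extends to a map of the same kind out of any extension of $\cC$.

\begin{lemma} \label{lem:relation}
If $F'\simeq\alpha F\beta$ for homotopy equivalences $\alpha,\beta$ over $\A$, then
\[
\A\langle Z\mid\delta Z=F\rangle\approx\A\langle Z'\mid\delta Z'=F'\rangle
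\]
through maps that fix $\A$.
\end{lemma}

\begin{proof}
Changing $F$ by $\delta H$ corresponds to the tame substitution $Z\mapsto Z+H$. By symmetry it remains to treat $F'=F\beta$. Adjoin $Z$, $Z'$, and a block $Y$ with $\delta Y=Z'+Z\beta$. Over $\A\langle Z\rangle$, the row $(Z',Y)$ is a block with target $\Cone(1)$. Over $\A\langle Z'\rangle$, the row $(Z,Y)$ is a block with target $\Cone(\beta)$. Both are acyclic.
\end{proof}

\subsection{Substitution} \label{ssec:subst}

Let $\A$ be a colored extension of $\cR$, let $T$ be a complex over $\cR$, and let $i$ be a color that occurs in neither $\cR$ nor $T$. Put $T_i=T$, and $T_j=\one_j$ for $j\ne i$. We define an extension $\A_T$ of $\cR$ by replacing each generator $x\notin\cR$, of type $(j,k)$, by a matrix of generators $\Phi(x):T_j\to T_k$ of degree $|x|$. The differential is given by
\[
\delta\Phi(x)=\Phi(\d x),
\]
where $\Phi$ is extended multiplicatively and is the identity on $\cR$. When $\A$ is not given as an extension of $\cR$, we write $\A_T$ for $(\cR*\A)_T$, where $*$ denotes free product.

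A complex $M$ over $\A$ gives a complex over $\A_T$. Its matrix is $\Phi(B_M)$ plus a diagonal block $B_T$ for each index of color $i$. For morphisms between such complexes $\Phi$ commutes with $\delta$. Hence substitution preserves homotopy equivalences, acyclic blocks, and cancellations. It also takes an elementary automorphism to a composition of elementary automorphisms.

Given cycles $w_1,\ldots,w_r\in\A$ of type $(i,i)$ and closed endomorphisms $W_1,\ldots,W_r$ of $T$ over $\cR$, all of degree $0$, set
\[
\A(T;W_1,\ldots,W_r)=\A_T\langle Z_1,\ldots,Z_r\mid\delta Z_k=W_k+\Phi(w_k)\rangle.
\]

\begin{lemma}[Substitution Lemma]
If $\theta:T\to T'$ is a homotopy equivalence over $\cR$ and $W_k'\simeq\theta^{-1}W_k\theta$, then
\[
\A(T;W_1,\ldots,W_r)\approx\A(T';W_1',\ldots,W_r').
\]
The equivalence preserves $\Phi(a)$ for each $a$ whose type does not involve $i$.
\end{lemma}

\begin{proof}
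By Lemma~\ref{lem:relation}, only the homotopy classes of the $W_k$ matter. We first treat two special cases.

\smallskip
\noindent{\it Case 1: $\theta$ is a closed block unitriangular or permutation matrix.} Send $\Phi(x)$ to $\theta\Phi(x)\theta^{-1}$, omitting the factor on any side where the color is not $i$, and send $Z_k$ to $\theta Z_k\theta^{-1}$. This is a DGA isomorphism composed of row and column operations with coefficients in $\cR$, so it is tame.

\smallskip
\noindent{\it Case 2: $T=T'\oplus C$ with $C$ contractible, and $\theta$ is the projection.} We may take $W_k=W_k'\oplus0$. Split each matrix into blocks, grouping a row or column coming from a color $j\neq i$ with $T'$. Treat the generators $x$ in order, and suppose that the earlier matrices have been made block diagonal. Then $\Phi(\d x)$ is block diagonal. The blocks of $\Phi(x)$ that involve $C$ are acyclic, and we cancel them, setting the off-diagonal ones equal to $0$. We do the same for the $Z_k$. The surviving blocks satisfy exactly the equations that define $\A(T';W_1',\ldots,W_r')$.

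\smallskip
In general, consider the complex $T[1]\oplus T\oplus T'$ with matrix
\[
\left[\begin{matrix}B_T&1&\theta\\0&B_T&0\\0&0&B_{T'}\end{matrix}\right].
\]
The unitriangular matrix with $\theta$ in position $(2,3)$ identifies it with $\Cone(1_T)\oplus T'$. On the other hand, the entry $1$ defines a closed morphism $\Cone(\theta)\to T$. This equals $\delta H$ for some $H$, and the corresponding unitriangular matrix identifies the complex with $\Cone(\theta)\oplus T$. The resulting map from $T$ to $T'$ is $\theta$, so the two cases imply the lemma.
\end{proof}

\subsection{A criterion for stable tame isomorphism}

Acyclic DGAs are known to be flexible with respect to stable tame isomorphism \cite{DR}, a fact used in \cite{MR}. The following result applies under a much weaker hypothesis.

\begin{theorem} \label{thm:criterion}
Suppose that $\A\approx\A'$, that $\chi(\A)=\chi(\A')$, and that $\one\simeq\one\oplus\one$ over $\A$. Then $\A$ and $\A'$ are stable tame isomorphic.
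\end{theorem}

\begin{proof}
We ignore colors. Every DGA $\cE$ in the chain from $\A$ to $\A'$ receives a map from $\A$. It therefore has a contractible complex $M_0=\Cone(\one\to\one\oplus\one)$, with $\chi(M_0)=1$.

Extensions of $\cE$, up to stable tame isomorphisms fixing $\cE$, form a commutative monoid under free product over $\cE$. We write it additively. Let $[M,N]$ be the class of $\cE\langle Y\mid\delta Y=0\rangle$, where $Y:M\to N$ has degree $0$. Other degrees can be absorbed into a shift of $M$.

Suppose that $M$ is contractible. The columns of $Y$ are then successive acyclic blocks, and each can be made closed by a tame substitution. Thus $[M,N]=\sum_j[M,\one[n_j]]$. If $N$ is the cone of the identity of $\one[n]$, then the columns satisfy $\delta Y_2=Y_1$, and replacing $Y_1$ by $\d Y_2$ exhibits the extension as a sequence of stabilizations. Hence $[M,\one[n]]+[M,\one[n+1]]=0$. These classes are therefore invertible, and, arguing symmetrically with rows, we obtain
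\begin{align*}
[M,N]&=\chi(N)\,[M,\one] &&\text{if $M$ is contractible,}\\
[M,N]&=\chi(M)\,[\one,N] &&\text{if $N$ is contractible.}
\end{align*}
Put $\varepsilon=[M_0,M_0]=[M_0,\one]=[\one,M_0]$. For contractible $M$ we get $[M,\one]=[M,M_0]=\chi(M)\varepsilon$, and likewise $[\one,M]=\chi(M)\varepsilon$. In particular, $\varepsilon$ is the same for every contractible $M_0$ with $\chi(M_0)=1$. Every acyclic block has class $\chi(M)\chi(N)\varepsilon$, and $\chi(M)\chi(N)$ is exactly its contribution to $\chi$.

For $r\in\Z$, let $\cE(r)$ be the stable tame isomorphism type of an extension of $\cE$ of class $r\varepsilon$. It is unchanged by tame isomorphisms of $\cE$. For a cancellation $\cC\to\overline{\cC}$, use the Cancellation Lemma to view $\cC$ as an extension of $\overline{\cC}$, and use the same $M_0$ for both. This gives
\[
\cC(r)=\overline{\cC}\bigl(r+\chi(\cC)-\chi(\overline{\cC})\bigr).
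\]
Therefore $\cE(\chi(\A)-\chi(\cE))$ is constant along the chain. At the two ends it is the type of $\A$ and the type of $\A'$.
\end{proof}

\section{Operations on Fronts}
\label{sec:operations}

All of our knots are assembled from copies of one basic piece by means of band sums and satellites. In this section we define these operations, and we follow their effect on the DGA, on the smooth type, and on representations.

\subsection{Open fronts}

\begin{definition}
An {\it open front} $D$ is a front in the half plane $x\le0$ with a $\Z$-valued Maslov potential and no right cusps. Its endpoints on the line $x=0$ are grouped into consecutive {\it pairs}. The upper and lower strands of each pair have potentials $m+1$ and $m$ for some $m$, the {\it level} of the pair. Some pairs are declared to be {\it capped}, and the others are called {\it bands}.
\end{definition}

Closing the capped pairs with right cusps produces a Legendrian tangle $\widehat D$. Its smooth isotopy class relative to the endpoints, as a tangle with the contact framing, is the {\it shape} of $D$. The rules of Section~\ref{ssec:CE} define a DGA $\A(D)$ over $\F$, generated by the crossings and the capped pairs. Any assignment of colors to the components of $\widehat D$ colors $\A(D)$. The {\it label} of a band with strands $k,k+1$ is the cycle $A_{k,k+1}$, and this makes $\A(D)$ a labeled DGA.

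If $\widehat D$ is a single arc, with label $w$, then capping its band gives a knot $K$, the {\it closure} of $D$. In this case
\begin{equation} \label{eq:closure}
\A_t(K)=\bigl(\A(D)\otimes\F[t^{\pm1}]\bigr)\langle z\mid\d z=t+w\rangle.
\end{equation}

We use three moves at the right edge of an open front.
\begin{itemize}
\item An {\it exchange} interchanges two adjacent pairs by means of four crossings.
\item An {\it inner crossing} applies to a band of level $m$ lying directly above a band of level $m-1$. It adds one crossing between the middle two of the four strands.
\item A {\it step down} on a band of level $m$ inserts a left cusp of level $m-1$ directly below it, performs an inner crossing, and caps the upper pair. A {\it step up} inserts a left cusp of level $m+1$ directly above it, performs an inner crossing, and caps the lower pair.
\end{itemize}
A step leaves a band of level $m-1$ or $m+1$ in place of the original one. None of the moves changes the diagonal block of $A$ belonging to any other pair.

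\begin{lemma} \label{lem:moves}
Up to equivalence, the moves act on the labeled DGA $\A=\A(D)$ as follows.
\begin{itemize}
\item[(i)] An exchange has no effect, provided that one of the two pairs is capped or has an invertible label.
\item[(ii)] Suppose that the upper and lower bands in an inner crossing have labels $v$ and $w$, one of which is invertible. Then the move adjoins a closed generator $q$ of degree $0$, and the labels become $vq$ and $qw$.
\item[(iii)] A step on a band with invertible label $w$ only replaces the label by $w^{-1}$. Two steps down on a band with any label $w$ give $\A[w^{-1}]$, with label $w$.
\end{itemize}
\end{lemma}

\begin{proof}
The diagonal blocks of $A$ for two adjacent pairs define complexes, which are shifts of $\Cone(v)$ and $\Cone(w)$. Since $\d A=A^2$, the off-diagonal block $F$ is a closed morphism between them. In (i) and (ii), one of the two complexes is contractible.

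For (i), Lemma~\ref{lem:braid} shows that the four crossings form a block $Y$ with $\delta Y=F$, and that the diagonal blocks are unchanged. We cancel $Y$.

For (ii), number the four strands $1,\ldots,4$ and write $F=\delta H$. Then
\[
A_{23}=\d H_{23},\qquad A_{13}=\d H_{13}+vH_{23},\qquad A_{24}=\d H_{24}+H_{23}w.
\]
The new crossing $q_0$ has $\d q_0=A_{23}$, and the new labels are $A_{13}+vq_0$ and $A_{24}+q_0w$. Take $q=q_0+H_{23}$.

For (iii), part (ii) shows that a step down adjoins $q$ and $c$ with $\d q=0$ and $\d c=1+wq$, and that the new label is $q$. The column $(c,q)^{\mathrm T}$ is a block with source $\Cone(w)$. If $w$ is invertible, this block is acyclic and $q\simeq w^{-1}$. A step up is the same, with $\d c=1+qw$ and the row $(q,c)$.

Two steps down give $\d c=1+wq$ and $\d c'=1+qq'$, with label $q'$. In homology $q$ has left inverse $w$ and right inverse $q'$. Hence $w$ is invertible and $q'\simeq w$. We may therefore adjoin $w^{-1}$, place the four new generators before $q$, and cancel $(c',q')^{\mathrm T}$ and then $(c,q)^{\mathrm T}$.
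\end{proof}

\begin{lemma} \label{lem:shape}
An exchange with a capped pair does not change the shape. If the two strands of a band belong to one arc of $\widehat D$, then a step up and a step down on this band produce the same shape.
\end{lemma}

\begin{proof}
In an exchange, the two strands of a capped pair both pass over or both pass under the other pair, so the cap can be pulled back.

After its cusps are smoothed, a step is a single crossing between the two strands of the band. For a step down, the overstrand is the incoming lower strand. For a step up, it is the lower branch of the new left cusp, which the cap joins to the incoming lower strand. So both steps add the same half twist to the band. Both also add two cusps to the arc, and hence change its framing by the same amount.
\end{proof}

From now on we move capped pairs out of the way without comment. We fix an even integer $\ell$ with $\ell\ge|m|+4$ for each level $m$ to which the following procedure will be applied. To {\it normalize} a band of level $m$, take two steps down and then further steps so as to finish at level $0$. We use a total of $\ell$ steps if $m$ is even, and $\ell+1$ steps if $m$ is odd. This replaces $\A$ by $\A[w^{-1}]$, and the label $w$ by $w^{(-1)^m}$. When both strands lie on one arc, its effect on the shape depends only on the parity of $m$.

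\subsection{Fusion and the annulus}

\begin{definition}
An open front $D$ is {\it standard} if each component of $\widehat D$ is an arc whose two ends form a band of level $0$, and each label is invertible. Here the arcs are given distinct colors.
\end{definition}

Stacking two standard fronts gives the free product of their labeled DGAs, and by Lemma~\ref{lem:moves}(i) we can reorder the bands at will.

To {\it fuse} two arcs with labels $v$ and $w$, give them the same color and place the first band directly above the second. Take one step down on the second band, perform an inner crossing, and cap the lower pair. This joins the two arcs into one. By Lemma~\ref{lem:moves}, it adjoins a closed generator $q$ and a generator $c$ with $\d c=1+qw^{-1}$, and the new label is $vq$. We cancel the row $(q,c)$. Thus, up to equivalence, {\it fusion merges the two colors and replaces the two labels by $vw$.}

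The basic piece is the following front, which we call the {\it annulus} $\An$. Begin with a left cusp of level $0$ above a left cusp of level $-1$, and perform an inner crossing. Take two steps down and then two steps up on the upper band. Perform a second inner crossing, and normalize both bands. Each step interchanges the two strands of a band, so the result has two arcs, each with both ends in one band.

After the first crossing $g$, both labels equal $g$. The four steps invert $g$, and the second crossing produces the labels $gq$ and $qg$. Inverting these amounts to inverting $q$. Hence $\An$ is standard, and
\begin{equation} \label{eq:annulus}
\A(\An)\approx\F\langle g,q\rangle[g^{-1}][q^{-1}],\qquad\text{with labels } gq \text{ and } (qg)^{-1}.
\end{equation}
Here $g$ and $q$ are closed of degree $0$, with types $(1,2)$ and $(2,1)$.

\subsection{Satellites}

Choose an arc of a standard front $D$, and integers $\mathbf m=(m_1,\ldots,m_n)$. Replace each strand of the arc by a group of $n$ parallel strands, numbered from the top, and add $m_j$ to the potential of the $j$-th one. Each left cusp on the arc becomes $n$ left cusps, one above another, followed by the braid that moves the upper branches above the lower branches. Each pair on the arc becomes two groups of $n$ strands. We {\it interleave} these groups, using the braid that brings their $j$-th strands together for every $j$. The $n$ resulting pairs are capped if the original pair was capped. This is the usual $n$-copy of the arc. Its band has become $n$ bands, of levels $m_1,\ldots,m_n$, which we normalize and fuse in this order.

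We need two versions of this operation.
\begin{itemize}
\item $Q$ is the operation just described, with $\mathbf m=(1,1,0,0,0)$.
\item For a nonzero polynomial $u=\sum_{j=1}^nX^{e_j}$, the operation $S_u$ has $m_j=2e_j$. In addition, before interleaving the two groups that come from the band, we insert a positive half twist into each of them.
\end{itemize}
Thus $S_u$ is the satellite with a full twist from \cite{NR}, followed by band sums of its components. Since the $n$-copy is a framed cable, Lemma~\ref{lem:shape} gives the following.

\begin{lemma} \label{lem:sameshape}
For each of the operations of stacking, fusion, $Q$, and $S_u$, the shape of the output is determined by the shape of the input. For $S_u$, it depends on $u$ only through the number of strands $u(1)$. \qed
\end{lemma}

\begin{definition}
A {\it pattern} $(\cR,T,W,\omega)$ consists of a DGA $\cR$ with one color, a complex $T$ over $\cR$, a closed endomorphism $W$ of $T$ of degree $0$, and an invertible cycle $\omega\in\cR$. An operation on standard fronts is {\it described by} this pattern if, whenever it is applied to an arc of $D$ with label $w$, the resulting labeled DGA is equivalent to
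\[
\A(D)_T\langle Z\mid\delta Z=W+\Phi(w)\rangle.
\]
Here $T$ is substituted for the color of the arc, the new arc has label $\omega$, and every other label $w'$ becomes $\Phi(w')$.
\end{definition}

By Sections~\ref{ssec:cancel} and~\ref{ssec:subst}, we may replace $\A(D)$ in this formula by any equivalent labeled DGA. The next theorem refines the satellite computations in \cite[Section 4.3]{NR}; see also \cite{Mi,LR}. We give a proof because we need the entire DGA and not only its augmentations.

\begin{theorem} \label{thm:satellite}
The operations $Q$ and $S_u$ produce standard fronts, and are described by the following patterns.
\begin{itemize}
\item[(i)] For $Q$, take a strictly upper triangular matrix of generators $B$ with $\d B=B^2$, and let $T=(\mathbf m,B)$. Take an upper triangular matrix of generators $W:T\to T$ with $\delta W=0$. Then
\[
\cR=\F\langle B,W\rangle[W_{11}^{-1}]\cdots[W_{55}^{-1}],\qquad\omega=W_{11}^{-1}W_{22}^{-1}W_{33}W_{44}W_{55}.
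\]
\item[(ii)] For $S_u$, let $T=\one^u$. Take a lower triangular $(u,u)$-matrix $V$ and an upper unitriangular $(u,u)$-matrix $U$ of closed generators. Then
\[
\cR=\F\langle V,U\rangle[V_{11}^{-1}]\cdots[V_{nn}^{-1}],\qquad W=VU^{-1},\qquad\omega=V_{11}\cdots V_{nn}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Before capping, each component of $D$ consists of one left cusp and its two strands. Call such a component a {\it hook}. The chosen arc is a chain of hooks $1,\ldots,s$, in which consecutive hooks are joined by a cap.

\smallskip
\noindent{\it Step 1: Left cusps and crossings.} At the left cusp of hook $a$, the lower branch of copy $j$ crosses the upper branch of copy $k$ for $j<k$. Apply Lemma~\ref{lem:braid}, listing the upper branches first. We have $A=\mat0100$ and $U=\mat10{B_a}1$, with $B_a$ a strictly upper triangular matrix of generators, and
\[
\widetilde A=\left[\begin{matrix}B_a&1\\B_a^2+\d B_a&B_a\end{matrix}\right].
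\]
Hence $\d B_a=B_a^2$. We attach the complex $(\mathbf m,B_a)$ to hook $a$, and $\one$ to each hook of the other arcs. Since the crossings of $D$ are colored by hooks, this defines $\delta$ on the matrices below.

We claim that each crossing $q$ of $D$ becomes a matrix of generators $\Phi(q)$ with $\delta\Phi(q)=\Phi(\d q)$, and that each matrix $A$ of $D$ becomes $\Phi(A)+\mathbf B$. Here $\mathbf B$ is block diagonal, with a block $B_a$ for each strand of hook $a$. We have just checked this at left cusps. At a crossing, put $U=\Phi(1+qE_{k,k+1})$. Lemma~\ref{lem:braid} gives the new matrix
\[
U^{-1}\bigl((\Phi(A)+\mathbf B)U+\d U\bigr)=U^{-1}\bigl(\Phi(A)U+\delta U\bigr)+\mathbf B.
\]
The vanishing of its $(k,k+1)$ block says that $\delta\Phi(q)=\Phi(\d q)$, and the claim follows.

\smallskip
\noindent{\it Step 2: Capped pairs.} Consider a pair with entry $y=A_{k,k+1}$, whose upper and lower strands lie on hooks $a$ and $b$. Its block is $\mat{B_a}{\Phi(y)}0{B_b}$. Interleaving has $U=\mat1C01$ with $C$ strictly lower triangular. By Lemma~\ref{lem:braid},
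\begin{equation} \label{eq:interleave}
\Phi(y)+\delta C\ \text{ is upper triangular,}
\end{equation}
and its diagonal entries belong to the $n$ new pairs. If the pair is capped, place the $n$ cusp generators on the diagonal of $C$. Then $\Phi(y)+\delta C$ is upper unitriangular.

Now enlarge $C$ to a full matrix of generators, and adjoin a strictly upper triangular matrix of generators $Y$, with
\[
\delta(1+Y)=0,\qquad\delta C=\Phi(y)+1+Y.
\]
This is an equivalence. Indeed, we recover the previous DGA by canceling $C_{jk}$ against $Y_{jk}$ for $j<k$, in order of increasing $k-j$. On the other hand,
\[
\d Y=B_a+B_b+B_aY+YB_b.
\]
So, again in order of increasing $k-j$, we can instead cancel $Y$ against whichever of $B_a,B_b$ has the larger index. This sets $Y=0$ and $B_a=B_b$, and leaves $\delta C=\Phi(1+y)$.

Doing this for all $s-1$ caps leaves a single matrix $B$. Apart from the crossings added at the band, the DGA is now $\A(D)_T$ with $T=(\mathbf m,B)$. The block of the band is $\mat B{\Phi(w)}0B$.

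\smallskip
\noindent{\it Step 3: The band.} For $Q$, interleaving adjoins a strictly lower triangular matrix $C$ satisfying \eqref{eq:interleave} with $y=w$. The same DGA results from adjoining an upper triangular $W$ and a full matrix $Z$, with $\delta W=0$ and $\delta Z=W+\Phi(w)$, and then canceling $Z_{jk}$ against $W_{jk}$ for $j\le k$. The labels of the five bands are the $W_{jj}$.

For $S_u$, Lemma~\ref{lem:braid} shows that the two half twists contribute upper unitriangular matrices $U'$ and $U$, with $\d U'=BU'$ and $\d U=BU$. The block of the band becomes $\mat0{(U')^{-1}\Phi(w)U}00$. We cancel $U'$ against $B$, which sets $U'=1$ and $B=0$. The half twists reverse the order of each group. In the original numbering, interleaving therefore adjoins generators $C_{jk}$ for $j<k$, with $\d C_{jk}=(\Phi(w)U)_{jk}$, and the labels are the diagonal entries of $\Phi(w)U$. The same DGA results from adjoining a closed lower triangular $V$ and a full matrix $Z'$ with $\d Z'=V+\Phi(w)U$, and canceling $Z'_{jk}$ against $V_{jk}$ for $j\ge k$. The labels are the $V_{jj}$. Finally we make the tame substitution $Z=Z'U^{-1}$.

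In both cases, normalizing and fusing the bands inverts their labels and gives the stated $\omega$.
\end{proof}

\subsection{Representations over a Leavitt algebra}

Fix $\sim$ and $\cL$ as in Section~\ref{ssec:leavitt}. Giving $\cL$ the zero differential, we can form complexes over $\cL$ as before.

\begin{definition}
A {\it representation} $\rho$ of a standard front $D$ assigns a complex $M_i$ over $\cL$ to each arc, and a morphism $\rho(x):M_i\to M_j$ of degree $|x|$ to each generator of type $(i,j)$. We require that $\delta\rho(x)=\rho(\d x)$, and that $\rho(w)\simeq1$ for each label $w$. If $M_i=\one^{u_i}$ for every $i$, we say that the $i$-th arc has {\it dimension} $u_i$.
\end{definition}

The possible dimensions depend only on the equivalence class of the labeled DGA. By conjugating, we may replace $u_i$ by any polynomial $u_i'\sim u_i$. Representations pass to stacked fronts, and to the fusion of two arcs of equal dimension.

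\begin{lemma} \label{lem:reps}
The annulus has a representation of dimensions $(u,v)$ whenever $u\sim v$. Moreover, a representation of $D$ with given dimensions yields the following, with the dimensions of the other arcs unchanged.
\begin{itemize}
\item[(i)] If $S_u$ is applied to an arc of dimension $uv$, there is a representation in which the new arc has dimension $v$.
\item[(ii)] If $Q$ is applied to an arc of dimension $u$, and $3v\sim2v+u$, there is a representation in which the new arc has dimension $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Whenever an inverted cycle is sent to $1$, we send the corresponding $H_{21}$ to $1$ and the other entries of $H$ to $0$. For the annulus, setting $g=q=1$ in \eqref{eq:annulus} gives dimensions $(u,u)$, and we then conjugate.

For (i) and (ii) we let the DGA $\cR$ of Theorem~\ref{thm:satellite} act on $\one^v$, with $W=1$ and $\omega=1$. This turns $T$ into a complex $T(v)$ over $\cL$. It then suffices to find a representation $\rho$ of $D$ that assigns $T(v)$ to the chosen arc. Indeed, we send the entries of $\Phi(x)$ to the blocks of $\rho(x)$, and $Z$ to a homotopy between $1$ and $\rho(w)$.

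In (i), take $V=U=1$. Then $T(v)=\one^{uv}$, and we use the given representation.

In (ii), choose an invertible matrix $\one^{2v}\oplus\one^u\to\one^{3v}$. Send the entries $B_{jk}$ with $j\le2<k$ to the blocks of its restriction to $\one^{2v}$, and the other entries of $B$ to $0$. Then $T(v)$ is isomorphic to $C\oplus\one^u$, where $C=\Cone(1_{\one^{2v}})$. Let $h$ be a contraction of $C$, and let $i$ be the color of the arc. For generators of type $(i,i)$, define $\rho_C(x)=h\rho_C(\d x)$ inductively, letting words that involve another color act as $0$. The direct sum of $\rho_C$ and the given representation is the required $\rho$.
\end{proof}

\section{Undecidability of Stable Tame Isomorphism}
\label{sec:main}

By a {\it Turing machine} we mean a deterministic machine with one tape, whose cells are numbered $0,1,2,\ldots$. It has an initial state $\sigma_0$, a halting state $\sigma_h$, and an instruction for every symbol and every state other than $\sigma_h$. It starts at cell $0$ of a blank tape, and is designed never to move off the left end. No algorithm decides whether such a machine halts.

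We can now state our main result precisely.

\begin{theorem} \label{thm:main}
There is an algorithm that assigns to each Turing machine $\TM$ fronts of two oriented Legendrian knots $K_1,K_2\subset\R^3$ with the following properties.
\begin{itemize}
\item[(i)] The knots are smoothly isotopic, have the same Thurston--Bennequin number, and have rotation number $0$.
\item[(ii)] If $\TM$ halts, then $\A_t(K_1)$ and $\A_t(K_2)$ are stable tame isomorphic, and hence so are $\A(K_1)$ and $\A(K_2)$.
\item[(iii)] If $\TM$ does not halt, then there is no unital graded ring homomorphism from the homology of $\A(K_2)$ to the homology or the characteristic algebra of $\A(K_1)$. The same holds for $\A_t$.
\end{itemize}
\end{theorem}

The proof occupies the rest of this section. We first deduce the results announced in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm:intro} and Corollary~\ref{cor:intro}]
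Each of the relations in Theorem~\ref{thm:intro} holds between $K_1$ and $K_2$ exactly when $\TM$ halts. If a procedure as in Corollary~\ref{cor:intro}(i) distinguished every pair with non-isomorphic homology, we could decide whether $\TM$ halts by running it alongside $\TM$. A bound as in Corollary~\ref{cor:intro}(ii) would reduce stable tame isomorphism to a finite search.
\end{proof}

\subsection{Encoding a machine}

We adapt Post's simulation of Turing machines by rewriting rules \cite{Po}, recording positions on the tape in exponents. For other undecidable problems over polynomial semirings, see \cite{Na}.

Let $\square$ be the blank symbol, and introduce a further symbol $\#$ to mark the end of the tape. Identify the states and symbols, including $\#$, with distinct integers in $\{1,\ldots,p-1\}$, for a suitable $p$. For a symbol $a$, a state $\sigma$, and $i\in\Z$, put
\[
a_i=X^{pi+a},\qquad[\sigma]_i=2X^{pi}+X^{pi+\sigma}.
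\]
We impose the following relations:
\begin{itemize}
\item[(R1)] $[\sigma]_0+a_0=[\sigma']_{\pm1}+b_0$, for each instruction which in state $\sigma$ reads $a$, writes $b$, enters state $\sigma'$, and moves by $\pm1$;
\item[(R2)] $[\sigma]_0+\#_0=[\sigma]_0+\square_0+\#_1$, for each $\sigma\ne\sigma_h$;
\item[(R3)] $[\sigma_h]_0=3$;
\item[(R4)] $3=3+X^j$, for $j=-1,0,1$.
\end{itemize}
From now on, $\sim$ and $\cL$ refer to these relations. Call a polynomial {\it large} if one of its coefficients is at least $3$. Let
\[
\kappa=[\sigma_0]_0+\#_0.
\]
Note that $\kappa(1)=4$, and that $2\kappa$ and the constant polynomial $4$ are large.

\begin{lemma} \label{lem:machine}
Any two large polynomials are equivalent under $\sim$. If $\TM$ halts, then $\kappa\sim4\sim X\kappa$. If $\TM$ does not halt, then $\kappa\not\sim2\kappa$ and $\kappa\not\sim X\kappa$.
\end{lemma}

\begin{proof}
Let $y$ be large. By (R4), $y\sim y+X^j$ for some $j$. For any such $j$ we have
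\[
y\sim y+3X^j\sim y+3X^j+X^{j\pm1}\sim y+X^{j\pm1}.
\]
Hence $y\sim y+y'$ for every polynomial $y'$. If $y'$ is also large, then $y\sim y+y'\sim y'$.

A {\it configuration} is a polynomial of the form
\[
[\sigma]_k+(a^0)_0+\cdots+(a^{n-1})_{n-1}+\#_n,
\]
where $k\in\Z$, $n\ge0$, and the $a^i$ are symbols other than $\#$. It has exactly one coefficient equal to $2$, at an exponent divisible by $p$, and no larger coefficient. The same is true of both sides of (R1) and (R2), and of the left side of (R3). So if $X^j$ times one of these sides is a summand of a configuration, then $p$ divides $j$, and the states and symbols must match. It follows that (R1) and (R2), applied in either direction, take configurations to configurations. At most one of them applies to a given configuration from left to right, and we call the result its {\it successor}. A configuration in state $\sigma_h$ has no successor. The successors of $\kappa$ follow the run of $\TM$, with the tape extended whenever the head reaches $\#$.

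If $\TM$ halts, then by (R3) $\kappa$ is equivalent to a large polynomial, and so is $X\kappa$.

Otherwise $\kappa$ lies in the set of configurations whose sequence of successors is infinite. Since successors are unique, this set is closed under (R1) and (R2) in both directions. Neither (R3) nor (R4) applies to any of its members. It therefore contains the whole equivalence class of $\kappa$. But $2\kappa$ and $X\kappa$ are not configurations.
\end{proof}

\subsection{Construction of the knots}

For each relation $u=v$ in (R1)--(R4), take an annulus, and apply $S_u$ to its first arc and $S_v$ to its second. Stack these fronts and fuse all of their arcs. Call the resulting front $J$.

Now let $u_1,u_2\in\{\kappa,4\}$. Stack $J$ with two annuli, and call the first arcs of these annuli arc $1$ and arc $2$. For $i=1,2$, apply $S_{u_i}$ to the second arc of the $i$-th annulus, and fuse the result with the arc of $J$. Apply $Q$ to the arc so obtained, and then fuse it with arc $2$. This gives a standard front $G(u_1,u_2)$ with two arcs.

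\begin{lemma} \label{lem:G}
The front $G=G(u_1,u_2)$ has a representation of dimensions $(u_1,u_2)$. Moreover, there is a complex $P$ over $\A(G)$ such that
\[
\one_1\simeq P^{u_1},\qquad\one_2\simeq P^{u_2},\qquad P^u\simeq P^v\ \text{ whenever } u\sim v.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reps}, $J$ has a representation of dimension $1$. Give the $i$-th annulus dimensions $(u_i,u_i)$. After $S_{u_i}$ its second arc has dimension $1$, so the representations pass to the fusion with $J$. Since $3u_2$ and $2u_2+1$ are large, $Q$ changes the dimension $1$ to $u_2$, as required for the last fusion.

In the annulus belonging to a relation $u=v$, the two substitutions turn $g$ into a homotopy equivalence $\one^u\simeq\one^v$. Let $0$ denote the color of the arc of $J$. Taking shifts and direct sums, we get $\one_0^u\simeq\one_0^v$ whenever $u\sim v$. In the same way, the two further annuli give $\one_i\simeq\one_0^{u_i}$. The operation $Q$ substitutes a complex for $\one_0$, and we take $P$ to be this complex.
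\end{proof}

Next we define an operation $\cO(u_1,u_2)$ on an arc of a standard front. Stack the front with $G(u_1,u_2)$, and fuse the given arc with arc $1$. Apply $Q$ to the result, and then fuse it with arc $2$. Put
\[
\cO=\cO(\kappa,4),\qquad\cO'=\cO(4,\kappa).
\]

\begin{definition}
Begin with an annulus. Apply $\cO$ and then $\cO'$ to its second arc, and fuse the result with its first arc. The closure of this front is $K_1$. The knot $K_2$ is defined in the same way, with $\cO'$ applied first and $\cO$ second.
\end{definition}

We use the same integer $\ell$ for all normalizations in both knots. The construction is clearly effective.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The two knots are produced by the same sequence of operations, except that certain occurrences of $S_\kappa$ and $S_4$ are interchanged. Since $\kappa(1)=4$, Lemma~\ref{lem:sameshape} shows that the two open fronts have the same shape. Their closures are thus isotopic as oriented framed knots, and in particular have the same $\tb$. Both have $\Z$-valued Maslov potentials, so their rotation numbers vanish.
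\end{proof}

The last operation used for $K_2$ is $\cO(\kappa,4)$, and no substitution is made for arc $2$ of its copy of $G(\kappa,4)$. For this arc, Lemma~\ref{lem:G} gives $\one_2\simeq P^4\simeq P^8\simeq\one_2\oplus\one_2$. Hence, whether or not $\TM$ halts,
\begin{equation} \label{eq:double}
\one\simeq\one\oplus\one\quad\text{over }\A_t(K_2)\text{ and over }\A(K_2).
\end{equation}

\subsection{The case of a machine that does not halt}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
The polynomials $3u_2$ and $2u_2+u_1$ are large. So by Lemmas~\ref{lem:reps} and~\ref{lem:G}, the operation $\cO(u_1,u_2)$ turns an arc of dimension $u_1$ into an arc of dimension $u_2$. Give the initial annulus of $K_1$ dimensions $(\kappa,\kappa)$. Its second arc has dimension $4$ after $\cO$, and dimension $\kappa$ after $\cO'$. The open front whose closure is $K_1$ therefore has a representation of dimension $\kappa$.

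The label acts as the identity, so by \eqref{eq:closure} we can extend this representation by $t\mapsto1$ and $z\mapsto0$. We obtain a graded homomorphism from $\A(K_1)$, and from $\A_t(K_1)$, to the graded algebra of endomorphisms of $\one^\kappa$ over $\cL$. It vanishes on boundaries, so it is defined on the homology and on the characteristic algebra.

By \eqref{eq:double}, there is an invertible $1\times2$ matrix with entries in the degree $0$ homology for $K_2$. A homomorphism as in (iii) would carry it to an invertible $(\kappa,2\kappa)$-matrix over $\cL$. By Theorem~\ref{thm:bergman} we would have $\kappa\sim2\kappa$, contrary to Lemma~\ref{lem:machine}.
\end{proof}

\subsection{The case of a machine that halts}

When $\TM$ halts, the two operations can be described without passing to matrices. A {\it weight} on a DGA is an additional $\Z$-grading of its generators that is preserved by $\d$.

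\begin{lemma} \label{lem:rankone}
If $\TM$ halts, then each of $\cO$ and $\cO'$ is described by a pattern of the form $(\cR,\one,v,\omega)$. Moreover, $\cR$ has a weight for which $v$ and $\omega$ are homogeneous of weight $1$.
\end{lemma}

\begin{proof}
Let $G=G(u_1,u_2)$ be the front used in the operation, with labels $\gamma_1,\gamma_2$. Let $(\cR_Q,T,W,\omega_Q)$ be the pattern of Theorem~\ref{thm:satellite}(i). Define $\cR=\A(G)_T$, an extension of $\cR_Q$, where $T$ is substituted for color $1$ and the two remaining colors are then merged. Applied to an arc of $D$ with label $w$, the operation gives
\[
\A(D)_T\langle Z\mid\delta Z=W+\Phi(w)\Phi(\gamma_1)\rangle,\qquad\text{with label }\omega=\omega_Q\Phi(\gamma_2),
\]
where $T$ is now regarded as a complex over $\cR$. By Lemma~\ref{lem:relation}, the operation is described by the pattern $(\cR,T,W\Phi(\gamma_1^{-1}),\omega)$.

Since $\TM$ halts, $u_1\sim u_2$, and Lemma~\ref{lem:G} gives $\one_1\simeq\one_2$ over $\A(G)$. Applying $\Phi$ produces a homotopy equivalence $\theta:T\to\one$ over $\cR$, with both $\theta$ and $\theta^{-1}$ coming from $\A(G)$. By the Substitution Lemma, the operation is described by $(\cR,\one,v,\omega)$, where
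\[
v=\theta^{-1}W\Phi(\gamma_1^{-1})\theta.
\]

Give the entries of $W$ weight $1$. Among the generators that invert $W_{jj}$, give $H_{21}$ weight $-1$ and $H_{12}$ weight $1$. Give all other generators of $\cR$ weight $0$. The differential preserves weights, and $v$ has weight $1$. The weight of $\omega$ is that of $\omega_Q$, namely $-1-1+1+1+1=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $(\cR,\one,v,\omega)$ and $(\cR',\one,v',\omega')$ describe $\cO$ and $\cO'$, as in Lemma~\ref{lem:rankone}. We now work over $\F[t^{\pm1}]$. Let $\cE=\cR'\langle g\rangle[g^{-1}]$, with $g$ closed of degree $0$. For cycles $a,b\in\cE$ of degree $0$, define
\[
\cC(a,b)=(\cE*\cR)\langle z_1,z_2\mid\d z_1=a+v,\ \d z_2=b+\omega\rangle.
\]

By \eqref{eq:closure} and \eqref{eq:annulus}, $\A_t(K_1)$ is equivalent to the extension of $(\cE*\cR)\langle q\rangle[q^{-1}]$ by three generators with
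\[
\d z=t+\omega'gq,\qquad\d z_1=(qg)^{-1}+v,\qquad\d z_2=v'+\omega.
\]
Once $z$ has been adjoined, we have $(qg)^{-1}\simeq t^{-1}g^{-1}\omega'g$. After a tame change of $z_1$ we may use the latter expression in $\d z_1$. Now order the generators so that $q$ and $z$ come last, followed only by the four generators that invert $q$. These four form an acyclic block, since $z$ already makes $q$ invertible. The column $(z,q)^{\mathrm T}$ is an acyclic block with source $\Cone(\omega'g)$. Canceling both blocks gives
\begin{equation} \label{eq:K1}
\A_t(K_1)\approx\cC(t^{-1}g^{-1}\omega'g,\ v').
\end{equation}

The same argument applies to $K_2$, with primed and unprimed symbols interchanged. It gives the extension of $\cE*\cR$ by two generators whose differentials are $t^{-1}g^{-1}\omega g+v'$ and $v+\omega'$. By Lemma~\ref{lem:relation}, we may multiply the first of these on the left by $tg$ and on the right by $g^{-1}$. Thus
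\begin{equation} \label{eq:K2}
\A_t(K_2)\approx\cC(\omega',\ tgv'g^{-1}).
\end{equation}

The family $\cC(a,b)$ has two symmetries. First, give $\cR$ a color of its own. The Substitution Lemma over $\cE$, with $T=T'=\one$ and $\theta=g^{-1}$, shows that
\[
\cC(a,b)\approx\cC(gag^{-1},gbg^{-1}).
\]
Second, multiply each generator of $\cR$ of weight $k$ by $t^k$, and multiply $z_1$ and $z_2$ by $t$. Since $v$ and $\omega$ have weight $1$, this is a tame isomorphism
\[
\cC(ta,tb)\cong\cC(a,b).
\]
Together the two symmetries take \eqref{eq:K1} to \eqref{eq:K2}. Hence $\A_t(K_1)\approx\A_t(K_2)$.

By part (i), $\chi(\A_t(K_1))=\tb(K_1)=\tb(K_2)=\chi(\A_t(K_2))$. In view of \eqref{eq:double}, Theorem~\ref{thm:criterion} shows that the two DGAs are stable tame isomorphic. Setting $t=1$ gives the same conclusion for $\A(K_1)$ and $\A(K_2)$.
\end{proof}

\section{The Fully Noncommutative DGA}
\label{sec:nc}

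In this section we turn to $\A(K,*)$. Here the last cusp of a closure imposes no relation on $\A(D)$, so we use a different pair of knots.

\begin{theorem} \label{thm:nc}
There is an algorithm that assigns to each Turing machine $\TM$ two smoothly isotopic Legendrian knots $K_0',K_1'$, with equal $\tb$ and rotation number $0$, such that the following hold. If $\TM$ halts, then $\A(K_0',*)$ and $\A(K_1',*)$ are quasi-isomorphic. Otherwise, there is no unital graded homomorphism from the homology of $\A(K_1',*)$ to that of $\A(K_0',*)$.
\end{theorem}

This implies Theorem~\ref{thm:intronc}. For the proof we need one more lemma.

\begin{lemma} \label{lem:nc}
If $K$ is the closure of a standard front $D$ with one arc, then the inclusion $\A(D)\subset\A(K,*)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $w$ be the label. Let $\cC\subset\A(K,*)$ be generated by $\A(D)$, $t$, and $z$, omitting $t^{-1}$. Since $\d z=t+w$, the inclusion $\A(D)\subset\cC$ is a quasi-isomorphism. Since $w$ is invertible, so is the class of $t$ in $H_*(\cC)$.

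The words $t^{n_0}x_1t^{n_1}\cdots x_rt^{n_r}$, where the $x_i$ are crossings or cusps, form a basis of $\A(K,*)$. Filter by the number of negative exponents $n_i$, which $\d$ does not increase. The lowest piece is $\cC$. In any later subquotient, let $N$ be the subcomplex spanned by the words with $n_0<0$. Left multiplication by $t$ is locally nilpotent on $N$. Splitting each word just before its first negative power of $t$ identifies the subquotient with $\cC\otimes_{\F[t]}N$. As $\cC$ is a complex of free right modules over the principal ideal domain $\F[t]$, the K\"unneth theorem applies. Both of its terms vanish, because $t$ acts invertibly on $H_*(\cC)$ and locally nilpotently on $H_*(N)$. So all later subquotients are acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Let $D$ be the result of fusing the two arcs of $G(\kappa,\kappa)$. For $e=0,1$, stack $D$ with an annulus, apply $S_{X^e}$ to the second arc of the annulus, and fuse all three arcs. Call the result $D_e$, and let $K_e'$ be its closure. By Lemma~\ref{lem:sameshape}, the two knots are isotopic as oriented framed knots, and both have rotation number $0$.

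In the pattern for $S_{X^e}$ we have $T=\one[2e]$, and $W=V$ is a single generator. The equation $\d Z=V+\Phi((qg)^{-1})$ already makes $V$ invertible. So we can cancel the generators that invert $V$, and then cancel $Z$ against $V$. Ignoring labels, we find that
\begin{equation} \label{eq:De}
\A(D_e)\approx\A(D)*\A(\An)_{\one[2e]},
\end{equation}
where $\one[2e]$ is substituted for the second color of the annulus.

Suppose that $\TM$ halts. By Lemmas~\ref{lem:machine} and~\ref{lem:G},
\[
\one\simeq P^\kappa\simeq P^{X\kappa}\simeq\one[2]\quad\text{over }\A(D).
\]
The Substitution Lemma, with $\cR=\A(D)$ and $r=0$, gives $\A(D_0)\approx\A(D_1)$. By Lemma~\ref{lem:nc}, the DGAs $\A(K_0',*)$ and $\A(K_1',*)$ are quasi-isomorphic.

Suppose that $\TM$ does not halt. The generator $g$ in \eqref{eq:De} shows that the homology of $\A(D_1)$ has a homogeneous unit of degree $-2$. By Lemmas~\ref{lem:reps} and~\ref{lem:G}, the front $D_0$ has a representation of dimension $\kappa$. By Lemma~\ref{lem:nc}, a homomorphism as in the statement would therefore produce an invertible $(\kappa,X\kappa)$-matrix over $\cL$. This contradicts Theorem~\ref{thm:bergman} and Lemma~\ref{lem:machine}.
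\end{proof}

\end{document}
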